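\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbD}{{\mathbb D}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calZ}{{\mathcal Z}}
\newcommand{\Xn}{X^\natural}
\newcommand{\An}{A^\natural}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\FM}{FM}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\codim}{codim}
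\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title[Vanishing theorems for coherent $\calD$-modules]
{Vanishing theorems for coherent $\calD$-modules on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the generic vanishing theorem for perverse sheaves on a complex abelian variety of dimension $g$ to all coherent $\calD$-modules, holonomic or not. If the characteristic variety has dimension $g+d$, then the de Rham cohomology of most rank one twists is concentrated in the degrees $0,\dots,d$. We describe the exceptional twists in terms of abelian subvarieties and determine the optimal bound for their codimension, for every abelian variety and every $d$. As applications we get a vanishing theorem for foliations and a formula for the cohomological dimension of any closed subvariety of a universal vector extension.
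\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex abelian variety of dimension $g$, and let $\Xn$ be the moduli space of line bundles with integrable connection on $X$. This is an algebraic group of dimension $2g$, analytically isomorphic to the torus of characters of $\pi_1(X,0)$. For a coherent algebraic $\calD_X$-module $M$ and $L\in\Xn$ we consider the finite-dimensional vector spaces
\[
 H^n_L(M)\;=\;\bbH^n\bigl(X,\DR(M\otimes L)\bigr),
\]
where the de Rham complex is placed in the degrees $-g,\dots,0$. The {\em defect} of $M\neq 0$ is the number $\dim\Ch(M)-g$, where $\Ch(M)\subseteq T^*X$ is the characteristic variety. It lies between $0$ and $g$, and it vanishes iff $M$ is holonomic.

\medskip

For each abelian subvariety $A\subseteq X$, restriction defines an epimorphism
\[
 \rho_A:\;\Xn\;\longrightarrow\;\An
\]
with kernel $(X/A)^\natural$. The fibres of these maps are called {\em linear} subvarieties. Under the Riemann-Hilbert correspondence, the vanishing theorem of Kr\"amer and Weissauer for perverse sheaves \cite[th.~1.1]{KW} says that for regular holonomic $M$ one has $H^n_L(M)=0$ for all $n\neq 0$, provided $L$ avoids finitely many proper linear subvarieties. Schnell \cite[th.~2.2 and 4.1]{Sch} proved this for all holonomic modules and showed that in degree $n$ these subvarieties can be taken of codimension $\geq 2|n|$. We remove the assumption of holonomicity.

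\begin{thm}\label{thm:main}
Let $M$ be a coherent $\calD_X$-module of defect $\leq d$, and let $r\geq 1$. Then there are finitely many abelian subvarieties $A_i\subseteq X$ and closed subvarieties $T_i\subset A_i^\natural$ with
\[
 \dim T_i\;\leq\;\min\Bigl\{\,\dim A_i-r,\;\frac{d\,(g+1)}{d+1}\,\Bigr\}
\]
such that for all $L$ outside the union of the sets $\rho_{A_i}^{-1}(T_i)$ we have
\[
 H^n_L(M)=0\quad\textnormal{for $n\leq -r$ and for $n\geq d+r$.}
\]
\end{thm}

For $d=0$ the $T_i$ are points, and we get back the two results quoted above. To discuss the general case we need some terminology. A subset of $\Xn$ will be called {\em $r$-thin} if it is contained in a finite union of sets $\rho_A^{-1}(T)$ with $T\subset\An$ closed and $\dim T\leq\dim A-r$. Since $\An$ has dimension $2\dim A$, such a $T$ has less than half the dimension of $\An$. We say that {\em most} $L$ have a property if the exceptions form a $1$-thin set. Thus for most $L$ the cohomology lives in the degrees $0,\dots,d$. Keeping the bound $d$ fixed, we define the {\em spectrum}
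\[
 \calS_r(M)\;=\;\bigl\{\,L\in\Xn \mid H^n_L(M)\neq 0
 \;\;\textnormal{for some $n\leq -r$ or some $n\geq d+r$}\,\bigr\}.
\]
It is a closed subset, empty for $r>g$, and we determine how large it can be.

\begin{thm}\label{thm:codim}
Let $1\leq r\leq g$, and let $m$ be the smallest integer $\geq r$ which is the dimension of an abelian subvariety of $X$. Then every coherent $\calD_X$-module $M$ of defect $\leq d$ satisfies
\[
 \codim\calS_r(M)\;\geq\;\max\{\,m+r,\;2m-d\,\}\;\geq\;2r,
\]
and all components of $\calS_r(M)$ of codimension $2r$ are linear. For every choice of $X$, $d$ and $r$ there is an $M$ for which the first inequality is an equality.
\end{thm}

For instance, on a simple abelian variety the exceptional twists form a set of dimension $\leq d$. We will see in section~\ref{sec:spectrum} that the range of degrees $0,\dots,d$ and the bound $\dim A_i-r$ in theorem~\ref{thm:main} are optimal as well: a set is contained in the spectrum $\calS_r(M)$ of some coherent module iff it is $r$-thin. One point remains open. We expect that the second bound on $\dim T_i$ can be lowered to $d$. We prove this for $d=0$ and for simple $X$, but not in general, see remark~\ref{rem:open}.

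\medskip

The theorem of \cite{KW} has been extended to arbitrary coefficient fields and compact complex tori by Bhatt, Schnell and Scholze \cite{BSS}, to positive characteristic by Weissauer \cite{We}, Esnault and Kerz \cite{EK}, and Roy Choudhury and Shuddhodan \cite{RS}, and to other commutative groups in \cite{Kr,FFK}. All this work concerns constructible sheaves, and we know of no earlier result for $d>0$. Closest to our approach is \cite{Sch}, from which we take the degeneration of connections to Higgs fields in section~\ref{sec:twists}. By itself this degeneration only gives codimension $\geq r$. To go further, Schnell applies a theorem of Simpson \cite{Si} to the constructible complex $\DR(M)$, whereas \cite{KW} and \cite{BSS} use the hard Lefschetz theorem. Neither tool is available for $d>0$.

\medskip

Our proof in sections~\ref{sec:twists} -- \ref{sec:proof} replaces them by two ingredients. The main one is proposition~\ref{prop:cone}, which computes the dimension of the asymptotic cone of an arbitrary subvariety of $\Xn$ in terms of abelian subvarieties. It rests on an obstruction class of the kind that Ueda \cite{Ue} attached to compact curves with flat normal bundle. The second ingredient is the idea of \cite{KW} to make a failure of vanishing visible in a high convolution power. We control these powers by the involutivity of characteristic varieties.

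\medskip

Via the Fourier-Mukai transform, theorem~\ref{thm:main} also turns into a statement about coherent sheaves. Let $\cd(Y)$ denote the largest degree in which some coherent sheaf on a variety $Y$ has non-zero cohomology. In section~\ref{sec:cd} we show

\begin{thm}\label{thm:cd}
For every non-empty closed subset $Y\subseteq\Xn$ we have
\[
 \cd(Y)\;=\;\max\,\bigl\{\,\dim(Y\cap\Lambda)-\tfrac12\dim\Lambda
 \;\mid\;\Lambda\subseteq\Xn\;\textnormal{linear}\,\bigr\}.
\]
\end{thm}

In particular $\cd(Y)\leq\frac12\dim Y$. If $X$ is simple, then by Serre's criterion a closed subvariety of $\Xn$ is affine iff its dimension is at most $g$.

\section{A vanishing theorem for foliations}\label{sec:foliations}

We begin with a geometric application of theorem~\ref{thm:main}. Let $Y$ be a smooth connected projective variety of dimension $n$, and let $f:Y\to X$ be a morphism with fibres of dimension $\leq e$. Let $\calF\subseteq T_Y$ be an involutive subbundle of corank $d$. For a vector bundle $\calE$ with a flat partial connection along $\calF$, the leafwise de Rham complex
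\[
 C(\calE)\;=\;\bigl[\,\calE\to\calF^*\otimes\calE\to\cdots\to
 {\textstyle\bigwedge^{n-d}}\calF^*\otimes\calE\,\bigr]
\]
starts in degree zero. In the analytic topology it resolves the sheaf of holomorphic sections of $\calE$ that are flat along the leaves. For $d>0$ and $\calE\neq0$ this sheaf is not constructible.

\begin{thm}\label{thm:foliation}
For most $L\in\Xn$ we have
\[
 \bbH^k\bigl(Y,C(\calE\otimes f^*L)\bigr)=0
 \quad\textnormal{unless}\quad n-d-e\;\leq\;k\;\leq\;n+e.
\]
\end{thm}

{\em Proof.} Let $\calD_\calF\subseteq\calD_Y$ be the subring generated by $\calO_Y$ and $\calF$. Then $\calE\otimes\det\calF^*$ is a right $\calD_\calF$-module. Let $M$ be the left $\calD_Y$-module that corresponds to the right module $(\calE\otimes\det\calF^*)\otimes_{\calD_\calF}\calD_Y$. Its characteristic variety is the conormal bundle of the foliation, so it has defect $d$. Since $\calD_Y$ is flat over $\calD_\calF$, the Spencer resolution gives $\DR(M\otimes f^*L)\cong C(\calE\otimes f^*L)[n-d]$. Hence the group in question is $H^{k-n+d}_L(f_+M)$.

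By lemma~\ref{lem:image} below, the modules $\calH^j(f_+M)$ have defect $\leq d$ and vanish for $j>e$. Theorem~\ref{thm:main} therefore gives the claim for $k>n+e$. By Serre duality our group is dual to $\bbH^{2n-d-k}(Y,C(\calE'\otimes f^*L^{-1}))$, where $\calE'=\calE^*\otimes\det(T_Y/\calF)^*$ carries the partial connection induced by that of $\calE$ and the Bott connection. This settles the case $k<n-d-e$. \qed

\section{Twists and their degeneration}\label{sec:twists}

We first recall the Fourier-Mukai transform of Laumon \cite{La} and Rothstein \cite{Ro}. Let $p,q$ be the projections of $X\times\Xn$ onto its factors, and let $\calP$ be the universal line bundle with relative connection, normalized to be trivial along $\{0\}\times\Xn$. Then
\[
 \FM(M)\;=\;Rq_*\DR_{X\times\Xn/\Xn}(p^*M\otimes\calP)
\]
defines an equivalence between the bounded derived categories of quasi-coherent $\calD_X$-modules and of quasi-coherent sheaves on $\Xn$. It matches the coherent objects on both sides, and its inverse is
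\begin{equation}\label{eq:inverse}
 \FM^{-1}(\calG)\;=\;Rp_*(\calP^{-1}\otimes q^*\calG)[g].
\end{equation}
The derived fibre of $\FM(M)$ at $L$ has cohomology $H^\bullet_L(M)$. So for any coherent module or complex $M$ the loci
\[
 S^n(M)\;=\;\{\,L\in\Xn\mid H^n_L(M)\neq 0\,\}
\]
are closed, and their union is the support of $\FM(M)$. At the generic point of an irreducible closed subset $Z$, the minimal free model of $\FM(M)$ is non-zero exactly in the degrees $n$ with $Z\subseteq S^n(M)$.

\medskip

Put $V=H^0(X,\Omega^1_X)$, so that $T^*X=X\times V$, and let $\gamma:T^*X\to V$ be the projection. For $\Sigma\subseteq T^*X$ and $\omega\in V$ we write $\Sigma_\omega=\{x\in X\mid(x,\omega)\in\Sigma\}$. Let $E(X)$ be the moduli space of triples $(\calL,\nabla,\lambda)$, where $\calL$ lies in the dual abelian variety $\hat X$ and $\nabla$ is an integrable $\lambda$-connection on $\calL$ with $\lambda\in\bbC$. It is a vector bundle on $\hat X$ and sits in an extension
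\begin{equation}\label{eq:extension}
 0\longrightarrow V\otimes\calO_{\hat X}\longrightarrow E(X)
 \stackrel{\lambda}{\longrightarrow}\calO_{\hat X}\longrightarrow 0.
\end{equation}
The fibre $\lambda=0$ is $\hat X\times V$. The fibre $\lambda=1$ is $\Xn$, which is the universal vector extension of $\hat X$. Hence the class of \eqref{eq:extension} defines an isomorphism $V^*\cong H^1(\hat X,\calO)$, see \cite{MM,Sch}.

\medskip

For an irreducible closed subset $Z\subseteq\Xn$, let $\calZ\subseteq E(X)$ be the closure of $\bbC^*\cdot Z$. Its fibre $\calZ_0\subseteq\hat X\times V$ over $\lambda=0$ is non-empty and has dimension $\dim Z$. We call the image $W(Z)\subseteq V$ of $\calZ_0$ the {\em asymptotic cone} of $Z$, and we define the {\em level}
\[
 \ell(Z)\;=\;g-\dim W(Z).
\]
The following argument is due to Schnell \cite{Sch}, who applies it to holonomic modules.

\begin{lem}\label{lem:higgs}
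Let $M$ be a coherent $\calD_X$-module, and let $Z\subseteq S^n(M)$ be closed and irreducible. Then for all $\omega\in W(Z)$ the set $\Ch(M)_\omega$ is non-empty and has dimension $\geq n$.
\end{lem}

{\em Proof.} Choose a good filtration of $M$. Its Rees module is flat over $\bbC[\lambda]$. Tensoring it with the universal $\lambda$-connection and taking relative de Rham cohomology, we get a bounded complex on $E(X)$ whose formation commutes with base change. This complex has coherent cohomology, as one sees by resolving the Rees module by modules induced from coherent $\calO_X$-modules. For $\lambda\neq0$ its fibre at $(\calL,\nabla,\lambda)$ computes $H^\bullet_L(M)$ for $L=(\calL,\nabla/\lambda)$. By semicontinuity its fibre at any point $(\calL,\omega)\in\calZ_0$ therefore has non-zero cohomology in degree $n$.

That fibre is $R\Gamma(X,\calL\otimes K)$, where $K$ is the Koszul complex which computes the derived restriction of $\gr M$ to $X\times\{-\omega\}$. The cohomology sheaves of $K$ are coherent, lie in degrees $\leq0$ and are supported on $\Ch(M)_{-\omega}=\Ch(M)_\omega$. The claim follows from Grothendieck's vanishing theorem. \qed

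\medskip

Negative degrees will be reduced to positive ones by duality.

\begin{lem}\label{lem:dual}
Let $M$ have defect $\leq d$, and let $Z\subseteq S^n(M)$ be closed and irreducible. Then for some $j\in\{0,\dots,d\}$ there is a coherent $\calD_X$-module $N$ of defect $\leq j$ with $Z^{-1}\subseteq S^{j-n}(N)$.
\end{lem}

{\em Proof.} By \cite[th.~2.7.2]{HTT} the space $H^n_L(M)$ is dual to $H^{-n}_{L^{-1}}(\bbD M)$. By \cite[th.~2.6.7]{HTT} the module $N_j=\calH^{-j}(\bbD M)$ vanishes unless $0\leq j\leq d$, and it has defect $\leq j$. The hypercohomology spectral sequence shows that $Z^{-1}$ is covered by the closed sets $S^{j-n}(N_j)$, hence it lies in one of them. \qed

\begin{cor}\label{cor:amplitude}
In the situation of lemma~\ref{lem:dual} we have $-\ell(Z)\leq n\leq d+\ell(Z)$.
\end{cor}

{\em Proof.} Lemma~\ref{lem:higgs} gives $\dim W(Z)+n\leq\dim\Ch(M)\leq g+d$, which is the upper bound. Applied to $N$ and $Z^{-1}$, the upper bound reads $j-n\leq j+\ell(Z^{-1})$. Finally $\ell(Z^{-1})=\ell(Z)$, since inversion is induced by the automorphism $-1$ of $X$. \qed

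\section{Asymptotic cones}\label{sec:cones}

In view of corollary~\ref{cor:amplitude} we have to understand the subvarieties of positive level. The asymptotic cone of $Z$ has smaller dimension than $Z$ when $\calZ_0\to V$ has compact fibres of positive dimension. We show that such fibres force $Z$ to have a small image under some $\rho_A$. No $\calD$-modules occur in this section.

\begin{prop}\label{prop:cone}
For every irreducible closed subset $Z\subseteq\Xn$ we have
\[
 \ell(Z)\;=\;\max_{A}\,\bigl(\dim A-\dim\rho_A(Z)\bigr),
\]
where $A$ runs through all abelian subvarieties of $X$, including $0$ and $X$.
\end{prop}

{\em Proof.} Let $T$ be the closure of $\rho_A(Z)$. The restriction map $E(X)\to E(A)$ shows that the surjection $V\to H^0(A,\Omega^1_A)$ sends $W(Z)$ into $W(T)$. Since $\dim W(T)\leq\dim T$, we get $\ell(Z)\geq\dim A-\dim T$. It remains to find an $A$ for which the opposite inequality holds.

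\medskip

Let $e\geq1$ be a common multiple of the multiplicities of the divisor $\lambda=0$ on the normalization of $\calZ$. Let $Y$ be the normalization of $\calZ$ in the field obtained by adjoining a root $t$ of $t^e=\lambda$. By Abhyankar's lemma the Cartier divisor $Y_0=\{t=0\}$ is generically reduced, hence reduced because $Y$ is normal. The morphism $Y_0\to W(Z)$ is proper and surjective. Choose a component $W\subseteq W(Z)$ of maximal dimension, and let $F$ be a connected component of the fibre of $Y_0$ over the generic point of $W$. Then $F$ is reduced and proper over $\bbC(W)$. So
\[
 \kappa\;=\;H^0(F,\calO_F)
\]
is a finite field extension of $\bbC(W)$, and $F$ is geometrically connected over $\kappa$.

\medskip

Denote by $\calO$ the sheaf-theoretic restriction of $\calO_Y$ to $F$. The local rings of $F$ are local rings of $Y_0$, hence $\calO/t\calO=\calO_F$. Put
\[
 R\;=\;H^0(F,\calO)\;\subset\;\bbC(Y)
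 \quad\textnormal{and}\quad
 R_k\;=\;H^0(F,\calO/t^k\calO)\quad\textnormal{for}\quad k\geq1.
\]
An element of $R$ or $R_k$ with non-zero image in $R_1=\kappa$ is invertible in every stalk, so it is a unit. The kernel of $R\to\kappa$ is $tR$, and no non-zero element of $R$ is divisible by all powers of $t$. Thus $R$ is a discrete valuation ring whose residue field is a subfield $\kappa_0\subseteq\kappa$. We will bound the transcendence degree of $\kappa_0$ over $\bbC$ from above and from below.

\medskip

Choose splittings of \eqref{eq:extension} on an open cover $(U_\alpha)$ of $\hat X$. They extend each linear form $\xi\in V^*$ to functions $\xi_\alpha$ on $E(X)|_{U_\alpha}$ with
\begin{equation}\label{eq:cocycle}
 \xi_\alpha-\xi_\beta\;=\;\lambda\cdot c_{\alpha\beta}(\xi),
\end{equation}
where $\xi\mapsto[c_{\alpha\beta}(\xi)]$ is an isomorphism $V^*\to H^1(\hat X,\calO)$. Since $\lambda=t^e$, the $\xi_\alpha$ glue to an element of $R_e$. So the image of $R_e\to\kappa$ is a subfield that contains $\bbC(W)$. Any element of $\kappa$ is a simple root of a monic polynomial over this subfield. Lift the polynomial to $R_e$. By Hensel's lemma the root lifts locally and uniquely to $\calO/t^e\calO$, and the local lifts glue. Hence $R_e\to\kappa$ is surjective. The exact sequences
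\[
 0\longrightarrow\kappa\stackrel{t^k}{\longrightarrow}R_{k+1}\longrightarrow R_k
\]
now show by induction that $R_e\to R_k$ is surjective for all $k\leq e$. It follows that the kernel of $R_e\to\kappa$ is $tR_e$.

\medskip

Next consider the connecting homomorphism $\partial:R_e\to H^1(F,\calO_F)$ of
\[
 0\longrightarrow\calO_F\stackrel{t^e}{\longrightarrow}\calO/t^{e+1}\calO
 \longrightarrow\calO/t^e\calO\longrightarrow0.
\]
It sends a section with local lifts $h_\alpha$ to the class of the cocycle $(h_\alpha-h_\beta)/t^e$. So it is a derivation, and it vanishes on the image of $R$. In particular $\partial(t)=0$, whence $\partial(tR_e)=0$. Therefore $\partial$ descends to a derivation of $\kappa$ over $\kappa_0$, that is, to a $\kappa$-linear map
\[
 \Omega^1_{\kappa/\kappa_0}\;\longrightarrow\;H^1(F,\calO_F).
\]
By \eqref{eq:cocycle} its image contains the pull-back of $H^1(\hat X,\calO)$. If $b$ denotes the dimension of the $\kappa$-span of this pull-back, we obtain
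\begin{equation}\label{eq:upper}
 b\;\leq\;\dim_\kappa\Omega^1_{\kappa/\kappa_0}\;=\;\dim W-\trdeg\kappa_0.
\end{equation}

\medskip

We can now define $A$. Let $F_j$ be resolutions of the irreducible components of $F\otimes_\kappa\bar\kappa$. The image of $\prod_j\mathrm{Alb}(F_j)$ in $\hat X\otimes\bar\kappa$ is an abelian subvariety. By Chow's rigidity theorem it is defined over $\bbC$, so it is the dual $\hat B$ of a quotient $B=X/A$. In the composite
\[
 H^1(\hat X,\calO)\otimes\bar\kappa\;\longrightarrow\;
 H^1(\hat B,\calO)\otimes\bar\kappa\;\longrightarrow\;
 \bigoplus\nolimits_j H^1(F_j,\calO)
\]
the first map is surjective and the second is injective. The composite factors over $H^1(F,\calO_F)\otimes_\kappa\bar\kappa$, hence
\begin{equation}\label{eq:b}
 g-\dim A\;=\;\dim B\;\leq\;b.
\end{equation}

\medskip

All the $F_j$ are contracted in $\hat A=\hat X/\hat B$. Since $F$ is geometrically connected, it therefore maps to a single point of the scheme $\hat A$. Let $U\subseteq\hat A$ be an affine open neighbourhood of this point. Then $E(A)|_U$ is affine, and its regular functions pull back to elements of $R$. The image of $Y$ in $E(A)$ has dimension $\dim\rho_A(Z)+1$, so
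\[
 \trdeg\Frac R\;\geq\;\dim\rho_A(Z)+1.
\]
The local ring of $Y$ at a generic point of $F$ dominates $R$, and its residue field has transcendence degree $\dim Y-1$. Elements of this local ring whose residues are algebraically independent over $\kappa_0$ are algebraically independent over $\Frac R$. Thus $\dim Y-1-\trdeg\kappa_0\leq\dim Y-\trdeg\Frac R$, and we get
\begin{equation}\label{eq:lower}
 \trdeg\kappa_0\;\geq\;\dim\rho_A(Z).
\end{equation}
Since $\dim W=g-\ell(Z)$, the estimates \eqref{eq:upper}, \eqref{eq:b} and \eqref{eq:lower} together say that $\ell(Z)\leq\dim A-\dim\rho_A(Z)$. \qed

\medskip

So $Z$ is $r$-thin iff $\ell(Z)\geq r$. We say that $A$ {\em computes the level} of $Z$ if it attains the maximum in the proposition. In this case the inclusion $Z\subseteq\rho_A^{-1}(\rho_A(Z))$ gives
\begin{equation}\label{eq:codim}
 \codim Z\;\geq\;2\dim A-\dim\rho_A(Z)\;=\;\dim A+\ell(Z)\;=\;2\ell(Z)+\dim\rho_A(Z).
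\end{equation}

\section{Characteristic varieties}\label{sec:char}

To bring the defect into play we use the symplectic form $\Omega$ on the cotangent bundle. The first two lemmas are well known, and we include them in the form that we need.

\begin{lem}\label{lem:rank}
Let $M$ be a coherent $\calD$-module on a smooth variety $Y$.
\begin{itemize}
\item[\em (a)] If $M$ has defect $\leq d$, then $\Omega^{d+1}$ pulls back to zero under every morphism from a smooth variety to $\Ch(M)$.
\item[\em (b)] If $\Omega^{d+1}$ vanishes on a dense open subset of the smooth locus of $\Ch(M)$, then $M$ has defect $\leq d$.
\end{itemize}
\end{lem}

{\em Proof.} Characteristic varieties are involutive \cite{Ga}. So on the smooth locus of a component of dimension $\dim Y+e$ the form $\Omega$ has rank $2e$. This proves (b), and in case (a) it shows that $\Omega^{d+1}$ vanishes on a resolution of each component. Any morphism from a smooth connected variety to $\Ch(M)$ lifts to one of these resolutions after a dominant \'etale base change, so (a) follows. \qed

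\begin{lem}\label{lem:image}
Let $f:Y\to X$ be a morphism from a smooth projective variety, and let $M$ be a coherent $\calD_Y$-module of defect $\leq d$. Let $\Gamma\subseteq Y\times V$ be the preimage of $\Ch(M)$ under the codifferential $\iota:Y\times V\to T^*Y$. Then each $\calH^j(f_+M)$ is coherent of defect $\leq d$. Over every point of its characteristic variety, the fibre of $f\times\mathrm{id}:\Gamma\to T^*X$ is non-empty and of dimension $\geq j$.
\end{lem}

{\em Proof.} Fix a good filtration of $M$. By the theory of filtered direct images \cite{LaF}, the module $\calH^j(f_+M)$ has a good filtration whose associated graded is a subquotient of
\[
 R^j(f\times\mathrm{id})_*\bigl(L\iota^*(\gr M)\otimes\omega_{Y/X}\bigr).
\]
The cohomology sheaves of $L\iota^*(\gr M)$ are coherent, lie in degrees $\leq0$ and are supported on $\Gamma$. This gives the coherence and the claim about the fibres. In particular, each component of $\Ch(\calH^j(f_+M))$ is dominated by a smooth locally closed subvariety of $\Gamma$. The symplectic forms of $T^*Y$ and $T^*X$ have the same pull-back to $Y\times V$, so the bound on the defect follows from lemma~\ref{lem:rank}. \qed

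\medskip

The third lemma will only be used for theorem~\ref{thm:codim}. For $d=0$ its proof is essentially the argument on Gau\ss\ maps in \cite[sect.~10]{KW}. The general case is a simple relative of the results of Ax \cite{Ax}.

\begin{lem}\label{lem:gauss}
Let $M$ be a coherent $\calD_X$-module of defect $\leq d$, and let $r\geq1$. Suppose that $W\subseteq V$ is closed and irreducible, with $\dim\Ch(M)_\omega\geq d+r$ for all $\omega\in W$. Then there is an abelian subvariety $A\subseteq X$ with
\[
 \dim A\;\geq\;r\quad\textnormal{and}\quad\codim W\;\geq\;\dim A-d.
\]
\end{lem}

{\em Proof.} We can find a smooth locally closed subvariety $Q\subseteq\Ch(M)$ which $\gamma$ maps to the smooth locus of $W$ by a smooth morphism of relative dimension $\geq d+r$. Fix $\omega\in\gamma(Q)$, put $U=T_\omega W\subseteq V$, and let $F\subseteq X$ be a connected component of $Q_\omega$. After shrinking $F$, the natural pairing $T_xF\times U\to\bbC$ has the same rank $k$ for all $x\in F$. The subspace $T_xF\subseteq T_{(x,\omega)}Q$ is isotropic with quotient $U$, and up to sign our pairing is the one induced by $\Omega$. So $\Omega$ has rank $\geq2k$ on $T_{(x,\omega)}Q$, and lemma~\ref{lem:rank} gives $k\leq d$.

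Now consider the vector bundle
\[
 I\;=\;\{\,(x,v)\in F\times U\;\mid\;v\textnormal{ vanishes on }T_xF\,\}
\]
of rank $\dim W-k$ on $F$. Every non-empty fibre $I_v$ of the projection $I\to U$ has a component $G\subseteq F$ of dimension $\geq\dim F-k\geq r$. The invariant form $v$ vanishes on the smooth locus of $G$, hence on the abelian subvariety generated by $G-G$, which has dimension $\geq r$. So the image of $I$ is covered by the countably many subspaces $H^0(X/A,\Omega^1)\subset V$ with $\dim A\geq r$. Since $I$ is irreducible, one of them contains the whole image. For this $A$ we get $\dim W-d\leq\dim W-k\leq g-\dim A$. \qed

\section{Proof of the vanishing theorem}\label{sec:proof}

Corollary~\ref{cor:amplitude} and proposition~\ref{prop:cone} already show that $\calS_r(M)$ is $r$-thin. For the second bound in theorem~\ref{thm:main} we start with the components of the support of a Fourier-Mukai transform, where a stronger estimate holds.

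\begin{lem}\label{lem:support}
Let $N$ be a coherent $\calD_X$-module of defect $\leq e$, and let $Z$ be an irreducible component of $\Supp\FM(N)$. If $A$ computes the level of $Z$, then
\[
 \dim\rho_A(Z)\;\leq\;e
 \quad\textnormal{and}\quad
 \dim A-\dim\rho_A(Z)\;\geq\;\codim\gamma(\Ch(N)).
\]
\end{lem}

{\em Proof.} The second estimate holds since $W(Z)\subseteq\gamma(\Ch(N))$ by lemma~\ref{lem:higgs}. For the first, put $\ell=\ell(Z)$, and let $C$ be the minimal free model of $\FM(N)$ at the generic point of $Z$. By corollary~\ref{cor:amplitude} it is concentrated in the degrees $-\ell,\dots,e+\ell$. The local ring at this point is regular of dimension $\codim Z$, so the local cohomology of $C$ vanishes in degrees $<\codim Z-\ell$. On the other hand, the cohomology of $C$ is non-zero and of finite length, so it agrees with the local cohomology. Hence $\codim Z-\ell\leq e+\ell$, and \eqref{eq:codim} gives the claim. \qed

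\medskip

We will also use the theorem of Gabber and Kashiwara, by which every coherent $\calD_X$-module has a finite filtration by coherent submodules whose graded pieces have equidimensional characteristic varieties \cite[app.~IV]{Bj}, \cite[sect.~2.4]{Ka}.

\medskip

{\em Proof of theorem~\ref{thm:main}.} Let $Z$ be an irreducible component of $S^k(M)$, where $k\leq-r$ or $k\geq d+r$. There are finitely many such $Z$. For each of them we must find an $A$ such that $\dim\rho_A(Z)$ satisfies both bounds. These bounds are non-decreasing in $d$, so by lemma~\ref{lem:dual} we may assume $k\geq d+r$. Then $\ell=\ell(Z)\geq r$ by corollary~\ref{cor:amplitude}. Put
\[
 n\;=\;\ell-r+2,
\]
and consider the convolution power $K=s_+(M^{\boxtimes n})$, where $s:X^n\to X$ is the addition map. We have $s^*L\cong L^{\boxtimes n}$ for all $L\in\Xn$, so the K\"unneth formula shows $H^\bullet_L(K)\cong H^\bullet_L(M)^{\otimes n}$. In particular $Z\subseteq S^{nk}(K)$.

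\medskip

Since $Z$ is irreducible, d\'evissage gives an integer $j$ and a subquotient $N$ of $\calH^j(K)$ with equidimensional characteristic variety such that $Z\subseteq S^{nk-j}(N)$. Let $e$ be the defect of $N$. Lemma~\ref{lem:image} shows $e\leq nd$, and corollary~\ref{cor:amplitude} shows
\begin{equation}\label{eq:first}
 n(d+r)\;\leq\;nk\;\leq\;j+e+\ell.
\end{equation}
Let $c$ be the codimension of $\gamma(\Ch(N))$, and let $\omega$ be a general point of a component of this codimension. Then $\dim\Ch(M)_\omega\leq d+c$, whereas $\dim\Ch(N)_\omega\geq e+c$ by equidimensionality. By lemma~\ref{lem:image} the addition map $(\Ch(M)_\omega)^n\to X$ has non-empty fibres of dimension $\geq j$ over all points of $\Ch(N)_\omega$. Hence
\begin{equation}\label{eq:second}
 j+e+c\;\leq\;n(d+c).
\end{equation}
From \eqref{eq:first} and \eqref{eq:second} we obtain $(n-1)(r-c)\leq\ell-r$. As $n-1>\ell-r$, this forces $c\geq r$.

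\medskip

Applying lemma~\ref{lem:support} to a component of $\Supp\FM(N)$ that contains $Z$, we find an abelian subvariety $A'$ with
\[
 \tau'\;=\;\dim\rho_{A'}(Z)\;\leq\;\min\{\,\dim A'-r,\;nd\,\}.
\]
If $A$ computes the level of $Z$ itself, we also have
\[
 \tau\;=\;\dim\rho_A(Z)\;=\;\dim A-\ell\;\leq\;\min\{\,\dim A-r,\;g-\ell\,\}.
\]
Therefore
\[
 (d+1)\min\{\tau,\tau'\}\;\leq\;d\tau+\tau'\;\leq\;d(g-\ell)+d(\ell-r+2)\;\leq\;d(g+1),
\]
so one of $A$ and $A'$ has the required properties. \qed

\section{The spectrum of a coherent $\calD$-module}\label{sec:spectrum}

We now discuss to what extent our estimates are sharp. If $\calG$ is a coherent sheaf on $X$ with support of dimension $n\leq d$, then $M=\calD_X\otimes\calG$ has defect $n$, and $H^\bullet_L(M)=H^\bullet(X,\calG\otimes L)$. Taking for $\calG$ the dual of an ample line bundle on a smooth subvariety of dimension $n$, we get $S^n(M)=\Xn$. So none of the degrees $0,\dots,d$ can be excluded for generic $L$. Concerning the exceptional twists we have

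\begin{prop}\label{prop:realize}
Let $A\subseteq X$ be an abelian subvariety, and let $T\subseteq\An$ be closed and irreducible of dimension $\tau$. Then there is a coherent $\calD_X$-module $M$ of defect $\leq\tau$ with $\rho_A^{-1}(T)\subseteq S^{\tau-\dim A}(M)$.
\end{prop}

{\em Proof.} The direct image under $i:A\hookrightarrow X$ is exact, it preserves the defect, and it satisfies $H^\bullet_L(i_+M)=H^\bullet_{\rho_A(L)}(M)$. So we may assume $A=X$. Let $U\subseteq T$ be a dense affine open subset, and consider the quasi-coherent $\calD_X$-module
\[
 N\;=\;p_*\bigl(\calP^{-1}|_{X\times U}\bigr).
\]
By \eqref{eq:inverse} the complex $\FM(N)$ is the direct image of $\calO_U[-g]$. Since $T$ has codimension $2g-\tau$, the derived fibre of this complex at the generic point of $T$ is non-zero in degree $g-(2g-\tau)=\tau-g$. Now $N$ is the filtered union of its coherent submodules, and the cohomology of the fibre commutes with this union. So $T\subseteq S^{\tau-g}(M)$ for some coherent submodule $M\subseteq N$.

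It remains to bound the defect. For $X'\subseteq X$ open and affine, $N(X')$ is a finite module over the ring $\calO(X'\times U)$ of dimension $g+\tau$. Filter it by the degree with respect to finitely many generators of the ring and the module. Functions and vector fields on $X'$ act by differential operators of order $\leq1$, so each of them raises the degree by a bounded amount. Hence $M(X')$ has Gelfand-Kirillov dimension $\leq g+\tau$. The same then holds for $\gr M(X')$, because linearly independent symbols lift to linearly independent sections. Thus $\dim\Ch(M)\leq g+\tau$. \qed

\medskip

Taking direct sums, we see that every $r$-thin set lies in the spectrum $\calS_r(M)$ of some coherent module $M$. The converse holds by theorem~\ref{thm:main}.

\medskip

{\em Proof of theorem~\ref{thm:codim}.} Let $Z$ be an irreducible component of $\calS_r(M)$. We claim that
\[
 \ell(Z)\;\geq\;\max\{\,r,\;m-d\,\}.
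\]
By lemma~\ref{lem:dual} it suffices to check this if $Z\subseteq S^k(M)$ for some $k\geq d+r$. Then $\ell(Z)\geq r$ by corollary~\ref{cor:amplitude}. By lemma~\ref{lem:higgs} we can apply lemma~\ref{lem:gauss} to a component of $W(Z)$ of maximal dimension, which gives $\ell(Z)\geq m-d$.

Now let $A$ compute the level of $Z$. Then $\dim A\geq\ell(Z)\geq r$, hence $\dim A\geq m$. So \eqref{eq:codim} shows
\[
 \codim Z\;\geq\;\dim A+\ell(Z)\;\geq\;\max\{\,m+r,\;2m-d\,\}.
\]
If $\codim Z=2r$, it follows that $\dim A=\ell(Z)=r$. Then $\rho_A(Z)$ is a point, and by dimension $Z$ is the whole fibre over it.

For the last claim apply proposition~\ref{prop:realize} with $\dim A=m$ and $\tau=\min\{d,m-r\}$. The resulting module has defect $\leq d$, and its spectrum $\calS_r(M)$ contains a subvariety of codimension $2m-\tau=\max\{m+r,2m-d\}$. \qed

\begin{rem}\label{rem:open}
\em By proposition~\ref{prop:realize}, the strongest conceivable form of theorem~\ref{thm:main} would have $\dim T_i\leq\min\{\dim A_i-r,\,d\}$. It holds for $d=0$ by theorem~\ref{thm:main} and for simple $X$ by theorem~\ref{thm:codim}. By lemma~\ref{lem:support} it holds for those components of $\calS_r(M)$ that are also components of $\Supp\FM(M)$, and the bound for the codimension that it predicts is exactly theorem~\ref{thm:codim}. We have not proved it in general. The difficulty is that lemma~\ref{lem:gauss} only sees the asymptotic cone of $Z$, whose image in $H^0(A,\Omega^1_A)$ can be smaller than the asymptotic cone of the closure of $\rho_A(Z)$.
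\end{rem}

\section{Cohomological dimension}\label{sec:cd}

The vanishing in negative degrees holds for all coherent modules, whatever their defect. By adjunction it therefore bounds the inverse Fourier-Mukai transform of every coherent sheaf.

\medskip

{\em Proof of theorem~\ref{thm:cd}.} Let $k$ denote the maximum on the right hand side. Let $Z\subseteq Y$ be closed and irreducible, and let $A$ compute its level. The fibres of $\rho_A$ are linear of dimension $2(g-\dim A)$, so $\dim Z-\dim\rho_A(Z)\leq k+g-\dim A$. In other words,
\[
 \codim Z-\ell(Z)\;\geq\;g-k.
\]
For any coherent $\calD_X$-module $M$, corollary~\ref{cor:amplitude} says that at the generic point of $Z$ the complex $\FM(M)$ has a free model in degrees $\geq-\ell(Z)$. So its local cohomology at this point vanishes in degrees $<g-k$. As this holds for all points of the scheme $Y$, the local cohomology sheaves of $\FM(M)$ with support in $Y$ vanish in these degrees. For any coherent sheaf $\calG$ supported on $Y$ we obtain
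\[
 \Hom(\calG,\FM(M)[i])\;=\;0\quad\textnormal{for}\quad i<g-k.
\]
Suppose $\calG\neq0$, put $K=\FM^{-1}(\calG)$, and let $M=\calH^j(K)$ be its highest non-zero cohomology module. The morphism $K\to M[-j]$ is non-zero, hence $j\leq k-g$. By \eqref{eq:inverse} the complex $Rp_*(\calP^{-1}\otimes q^*\calG)$ then lies in degrees $\leq k$. So does its derived fibre at the origin, which is $R\Gamma(\Xn,\calG)$. This proves $\cd(Y)\leq k$.

\medskip

For the opposite inequality let $Z$ be a component of $Y\cap\Lambda$, where $\Lambda$ is a translate of $(X/A)^\natural$. Since $\cd(Y)\geq\cd(Z)$, we may translate and replace $X$ by $X/A$. We then have to show that $\cd(Z)\geq\dim Z-g$. Put $c=\codim Z$. The variety $\Xn$ is quasi-projective, so for a sufficiently negative twist $\calG$ of $\calO_Z$ we have
\[
 \Ext^c(\calG,\calO_{\Xn})\;=\;
 H^0\bigl(\Xn,\mathcal{E}xt^c(\calG,\calO_{\Xn})\bigr)\;\neq\;0.
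\]
Now $\calO_{\Xn}=\FM(\delta_0)$ for the Dirac module $\delta_0$ at the origin. So there is a non-zero morphism $\FM^{-1}(\calG)\to\delta_0[c]$, and $\FM^{-1}(\calG)$ has non-zero cohomology in some degree $\geq-c$. Thus $R^ip_*(\calP^{-1}\otimes q^*\calG)\neq0$ for some $i\geq g-c=\dim Z-g$. The sections of this sheaf over an affine open subset of $X$ form the $i$-th cohomology group of a quasi-coherent sheaf on $Z$. That sheaf is a filtered union of coherent ones, hence $\cd(Z)\geq i$. \qed

\end{document}
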